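\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\F}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\labelenumi}{(\alph{enumi})}

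\title{Calder\'on--Zygmund theory for nonlinear systems of SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove maximal $L^q$-regularity for stochastic equations and Uhlenbeck systems of $p$-Laplace type,
$$du=\Div\big(S(\nabla u)+H\big)\,dt+\big(\Phi(\nabla u)+g\big)\,dW .$$
For all $1<p<q<\infty$, the periodic solution of the homogeneous degenerate model with $u(0)=0$ satisfies
$$\E\int_\Q|\nabla u|^q\,dx\,dt\le c\,\E\int_\Q\big(|H|^{\frac q{p-1}}+|g|^{\frac{2q}p}\big)\,dx\,dt ,$$
with a constant that does not depend on the dimension. No differentiability of the data is needed. The gradient noise $\Phi$ may be nonlinear and as strong as the diffusion: its size is restricted only by stochastic parabolicity. This extends both Krylov's linear $L^q$-theory and the nonlinear Calder\'on--Zygmund theory of deterministic systems. We also obtain interior estimates, which allow continuous coefficients, and, for $\Phi=0$, estimates up to the boundary of convex domains.
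\end{abstract}

\section{Introduction}

The subject of this paper is the integrability of the gradient of solutions $u:\Q\to\R^D$, $\Q=(0,T)\times G$, to
\begin{equation}\label{eq:main}
du=\Div\big(S(\nabla u)+H\big)\,dt+\big(\Phi(\nabla u)+g\big)\,dW,\qquad u(0)=u_0 .
\end{equation}
Here $G$ is a $d$-dimensional domain or torus, $W$ is a cylindrical Wiener process, and $H$, $g$ are random fields. The model for $S$ is
$$S(\xi)=(\mu^2+|\xi|^2)^{\frac{p-2}2}\xi,\qquad 1<p<\infty,\quad\mu\ge0 .$$
The map $\Phi$ may grow like $|\xi|^{p/2}$, in which case the noise scales like the diffusion. A scalar example, driven by one Brownian motion $\beta$, is
\begin{equation}\label{eq:example}
du=\Div\big(|\nabla u|^{p-2}\nabla u+H\big)\,dt+\big(\alpha|\nabla u|^{\frac p2}+g\big)\,d\beta,\qquad\alpha^2<\frac{8(p-1)}{p^2}.
\end{equation}
The condition on $\alpha$ is stochastic parabolicity. Under this condition the variational theory \cite{KR,PR} bounds the integral of $|\nabla u|^p$ by that of $|H|^{p'}+|g|^2$, where $p'=p/(p-1)$. The Calder\'on--Zygmund problem asks whether this bound survives when both integrands are raised to an arbitrary power greater than one.

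The answer is known in two cases. For deterministic systems it is due to Iwaniec \cite{Iw} and DiBenedetto and Manfredi \cite{DM} in the stationary case, and to Acerbi and Mingione \cite{AM} in the parabolic case with $p>\frac{2d}{d+2}$; see \cite{Bo} for boundary estimates. For linear SPDEs it is Krylov's $L^q$-theory \cite{Kr}, which has grown into the theory of stochastic maximal regularity \cite{NVW,AV}. There, nonlinear terms of highest order enter only as small perturbations. For nonlinear stochastic problems the closest results we know are the following.
\begin{itemize}
\item Breit \cite{Br} treats $du=\Div S(\nabla u)\,dt+\Phi(u)\,dW$ for non-degenerate $S$ with Uhlenbeck structure and $p>2-\frac4d$. He shows that $\nabla u$ lies locally in every $L^q$. His Moser iteration differentiates the system, so the noise coefficient has to be $C^1$ and the initial datum has to lie in every $W^{1,q}$.
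\item Strong solutions and their regularity in time are studied in \cite{Ge,Wi}, again for differentiable noise.
\item For $p=2$, estimates of Meyers type give an exponent slightly above $2$ \cite{Ag,BV}.
\item Bounds and continuity for $u$ itself under gradient noise are proved in \cite{BF,DG,ASV}.
\end{itemize}
To our knowledge, the Calder\'on--Zygmund estimate has not been available for the stochastic $p$-Laplacian with $p\neq2$, even for additive noise. Nor has it been available for $p=2$ with a nonlinear gradient noise that is not small. We prove it for arbitrary scalar equations and for systems with Uhlenbeck structure. Our results are the following.
\begin{itemize}
\item Let $G$ be a torus, or let $G$ be smooth and convex with Dirichlet conditions, $S$ isotropic and $\Phi=0$. For all $1<p<q<\infty$ and $u_0=0$,
\begin{equation}\label{eq:CZ}
\E\int_\Q|\nabla u|^q\,dx\,dt\le c\,\E\int_\Q\big(\mu^q+|H|^{\frac q{p-1}}+|g|^{\frac{2q}p}\big)\,dx\,dt .
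\end{equation}
The constant is independent of $d$, $D$, $G$, $T$ and $\mu$. General initial data enter through a trace functional, which is also controlled at all later times (Theorem \ref{thm:global}).
\item If the data are bounded, a power of $|\nabla u|$ is exponentially integrable (Theorem \ref{thm:exp}).
\item An interior version of \eqref{eq:CZ} holds for every weak solution in any domain, with gradient noise (Theorem \ref{thm:local}). The coefficients may then depend continuously on $x$ (Corollary \ref{cor}).
\end{itemize}

\begin{remark}
\begin{enumerate}
\item The exponents in \eqref{eq:CZ} are dictated by scaling. For \eqref{eq:example}, the change $u\mapsto su(s^{p-2}t,x)$ multiplies $H$ by $s^{p-1}$ and $g$ by $s^{p/2}$.
\item In the setting of \cite{Br} we obtain $\nabla u\in L^q_{loc}$ for all $q$, almost surely, assuming only $|\Phi(u)|\le c(1+|u|)$. If $p>\frac{2d}{d+2}$, initial data in $L^2$ suffice.
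\item If $p>2$, the same conclusion holds for the $p$-Laplace system with transport noise whose coefficients are merely bounded and measurable, of any size.
\item Systems need some structure. For $S$ this is shown by the examples in \cite{SY}. For $\Phi$, take the complex equation $du=u_{xx}\,dt+i\alpha u_x\,d\beta$ from \cite{KL}; see also \cite{BrV,DLZ}. It is stochastically parabolic for $\alpha^2<2$. If $u_0=e^{inx}$, then $\E|u|^q=\exp\big(qn^2t(\frac{q-1}2\alpha^2-1)\big)$. Thus the estimate fails as soon as $(q-1)\alpha^2>2$.
\end{enumerate}
\end{remark}

The method is as follows. As in \cite{CP,AM}, we derive an inequality between level sets of $|\nabla u|$. The proof in \cite{AM} compares $u$ with a regular solution on cylinders selected by an exit time argument. These cylinders depend on the future of the path, so It\^o's calculus cannot be used on them. We use no covering. For each level $\lambda$ we solve one auxiliary system, driven by the same Wiener process, in which \emph{the data are switched off wherever the gradient of the unknown exceeds $\lambda$}. Its solution $v$ is adapted and satisfies $|\nabla v|\le2\lambda$, however rough the data are (Section \ref{sec:max}). The energy inequality for $u-v$ is then the level set inequality we need (Section \ref{sec:global}). For interior estimates we add a feedback term which pulls $v$ towards $u$ (Section \ref{sec:local}).

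Several ingredients have a history. That Lipschitz bounds depend only on the behaviour of a system at large gradients goes back to Chipot and Evans \cite{CE}. Gradient bounds under nonlinear gradient noise were derived from It\^o's formula for mean curvature flow in \cite{DHR}. Convexity of the domain is used as in \cite{Gr,CM}. The feedback term is borrowed from data assimilation \cite{AOT}.

\section{Probability framework}

Let $(\Omega,\F,(\F_t),\mathbb P)$ be a stochastic basis satisfying the usual conditions, and let $W=(\beta_k)_{k\in\mathbb N}$ be a sequence of independent $(\F_t)$-Brownian motions. Noise coefficients take values in $\ell^2=\ell^2(\mathbb N;\R^D)$, and $g\,dW=\sum_kg_k\,d\beta_k$. All norms $|\cdot|$ are Euclidean or $\ell^2$-norms. The columns of $\xi\in\R^{d\times D}$ are written $\xi^\alpha\in\R^d$. We often omit $dx\,dt$.

Fix $1<p<\infty$, $\mu\ge0$ and $\Lambda\ge1$. The maps $S$ and $\Phi$, with values in $\R^{d\times D}$ and $\ell^2$, may depend on $(\omega,t)$ in a progressively measurable way. They are continuous in $\xi$, vanish at $\xi=0$, and are $C^1$ where $\mu+|\xi|>0$. We assume
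\begin{equation}\label{eq:par}
\begin{aligned}
|DS(\xi)\zeta|&\le\Lambda(\mu+|\xi|)^{p-2}|\zeta|,\\
2DS(\xi)(\zeta,\zeta)-|D\Phi(\xi)\zeta|^2&\ge\Lambda^{-1}(\mu+|\xi|)^{p-2}|\zeta|^2 .
\end{aligned}
\end{equation}
The second line is stochastic parabolicity. Nothing more is required if $D=1$. If $D\ge2$ we always assume Uhlenbeck structure \cite{Uh} in the form
\begin{equation}\label{eq:Uhl}
S^\alpha(\xi)=\mathsf a(|\xi|)\,\xi^\alpha,\qquad\Phi_k^\alpha(\xi)=b_k(|\xi|)\cdot\xi^\alpha ,
\end{equation}
where $\mathsf a:(0,\infty)\to\R^{d\times d}$ and $(b_k):(0,\infty)\to\ell^2(\mathbb N;\R^d)$ are $C^1$.

The letter $c$ denotes constants depending only on $p$ and $\Lambda$, unless further dependence is indicated. Put $\kappa=(\mu+|\xi|+|\xi'|)^{p-2}$. The mean of $(\mu+|\cdot|)^{p-2}$ over the segment from $\xi'$ to $\xi$ is comparable to $\kappa$. Hence \eqref{eq:par} and Jensen's inequality give
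\begin{equation}\label{eq:mono}
\begin{gathered}
2\big(S(\xi)-S(\xi')\big):(\xi-\xi')-|\Phi(\xi)-\Phi(\xi')|^2\ge c^{-1}\kappa|\xi-\xi'|^2,\\
|S(\xi)-S(\xi')|\le c\kappa|\xi-\xi'|,\qquad|\Phi(\xi)-\Phi(\xi')|^2\le c\kappa|\xi-\xi'|^2 .
\end{gathered}
\end{equation}
The data $H$ and $g$ are progressively measurable, and
$$Y:=|H|^{p'}+|g|^2\in L^1(\Omega\times\Q).$$

\begin{definition}[weak solution]
A progressively measurable
$$u\in L^2\big(\Omega;C([0,T];L^2(G))\big)\cap L^p\big(\Omega\times(0,T);W^{1,p}(G)\big)$$
is a weak solution to \eqref{eq:main} if for every $\varphi\in C_0^\infty(G;\R^D)$, almost surely for all $t$,
$$\int_G(u(t)-u_0)\cdot\varphi=-\int_0^t\!\!\int_G\big(S(\nabla u)+H\big):\nabla\varphi+\sum_k\int_0^t\!\!\int_G\big(\Phi_k(\nabla u)+g_k\big)\cdot\varphi\,dx\,d\beta_k .$$
\end{definition}

All our results concern an arbitrary weak solution. So $H$ and $g$ may themselves be functions of $u$ and $\nabla u$. It\^o's formula for the squared $L^2$-norm \cite{KR,PR} will be applied, after the usual localisation, with the space $W^{1,p}\cap L^2$. This is possible for every $p>1$.

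Global estimates are proved in two settings.
\begin{itemize}
\item[(P)] $G$ is a flat torus.
\item[(D)] $G\subset\R^d$ is bounded, smooth and convex, $u$ has zero boundary values, $S(\xi)=\nu(|\xi|)\xi$ with a scalar function $\nu$, and $\Phi=0$.
\end{itemize}
Let $\Lip_\lambda$ be the set of $f\in W^{1,\infty}(G;\R^D)$ with $|\nabla f|\le\lambda$, and with zero boundary values in case (D). It is closed and convex in $L^2(G)$. For $r>2$ and $\rho\ge0$ we define the trace functional
$$[f]_{r,\rho}^r:=\int_\rho^\infty\lambda^{r-3}\dist_{L^2}(f,\Lip_\lambda)^2\,d\lambda,\qquad[f]_r:=[f]_{r,0}.$$

\section{A maximum principle for the gradient}\label{sec:max}

In this section we assume (P) or (D). Given $\lambda\ge\mu$ and $0<a\le\lambda$, fix a smooth function $\chi:\R^{d\times D}\to[0,1]$ with
$$\chi(\xi)=1\ \text{ if }|\xi|\le\lambda,\qquad\chi(\xi)=0\ \text{ if }|\xi|\ge\lambda+a,\qquad|\nabla\chi|\le2/a .$$

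\begin{proposition}[Lipschitz comparison process]\label{prop}
There is $\delta_0=\delta_0(p,\Lambda)\in(0,1)$ with the following property. Let $K\ge0$, and let $H_0$, $g_0$ be progressively measurable with
\begin{equation}\label{eq:small}
|H_0|\le\delta_0\,a\lambda^{p-2},\qquad|g_0|\le\delta_0\,a\lambda^{\frac{p-2}2}.
\end{equation}
Let $v_0\in L^2(\Omega,\F_0;L^2(G))$ and the progressively measurable process $\Pi\in L^2(\Omega\times\Q)$ take values in $\Lip_\lambda$. Then for all large $n$ there is an adapted process $v=v_n\in L^2(\Omega;C([0,T];L^2(G)))$ with $v(0)=v_0$,
\begin{equation}\label{eq:v}
\begin{aligned}
dv={}&\Big[\Div\big(S(\nabla v)+\chi(\nabla v)H_0+E_n\big)+K(\Pi-v)\Big]dt\\
&+\big(\Phi(\nabla v)+\chi(\nabla v)g_0+e_n\big)\,dW ,
\end{aligned}
\end{equation}
and, almost surely,
$$v(t)\in\Lip_{\lambda+a}\quad\text{for all }t .$$
The errors satisfy $|E_n|\le c\lambda^{p-1}$ and $|e_n|\le c\lambda^{p/2}$, and they tend to zero in measure on $\Omega\times\Q$.
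\end{proposition}

\begin{proof}
\emph{Step 1: regularisation.} Mollifying in $x$, after a cut-off near $\partial G$ in case (D), we obtain $H_n$ and $g_n$. They satisfy \eqref{eq:small}, have bounded $x$-derivatives and compact support in $G$, and converge to $H_0$, $g_0$ in measure.

Next we remove the degeneracy at $\xi=0$. Let $\phi$ be a smooth radial probability density on the unit ball of $\R^{d\times D}$. Let $\vartheta$ be a smooth radial cut-off function, equal to $1$ for $|\xi|\le\lambda/4$ and to $0$ for $|\xi|\ge\lambda/2$. For $J=S$ and $J=\Phi$ put
$$J_n(\xi)=\int J\big(\xi+n^{-1}\vartheta(\xi)\zeta\big)\phi(\zeta)\,d\zeta .$$
Then $J_n=J$ for $|\xi|\ge\lambda/2$, and $J_n\to J$ uniformly in $(\omega,t,\xi)$. For $|\xi|\le\lambda/4$ the map $J_n$ is a convolution. Since $(\mu+|\xi|)^{p-2}$ is locally integrable, $DJ_n$ is bounded there. By Jensen's inequality, $(S_n,\Phi_n)$ is stochastically parabolic there with a positive constant depending on $n$. The same holds for $\lambda/4\le|\xi|\le\lambda/2$ and large $n$, because $n^{-1}\nabla\vartheta\to0$. In case (D), rotation invariance shows that $S_n(\xi)$ is again a non-negative radial multiple of $\xi$.

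Finally we modify the coefficients for large $\xi$. Take smooth functions $\pi,\psi$ with values in $[0,1]$. Let $\pi$ be non-decreasing, with $\pi=0$ on $[0,2\lambda]$ and $\pi=1$ on $[3\lambda,\infty)$. Let $\psi=1$ on $[0,3\lambda]$ and $\psi=0$ on $[4\lambda,\infty)$. Define
\begin{align*}
\tilde S(x,\xi)&=\psi(|\xi|)S_n(\xi)+N\pi(|\xi|)\xi+\chi(\xi)H_n(x),\\
\tilde\Phi(x,\xi)&=\psi(|\xi|)\Phi_n(\xi)+\chi(\xi)g_n(x).
\end{align*}
These maps are $C^1$ and globally Lipschitz. We claim that for some $\gamma_n>0$
\begin{equation}\label{eq:par2}
2D_\xi\tilde S(\zeta,\zeta)-|D_\xi\tilde\Phi\,\zeta|^2\ge\gamma_n|\zeta|^2\quad\text{everywhere}.
\end{equation}
On the support of $\nabla\chi$ we have $\mu+|\xi|\in[\lambda,3\lambda]$. There the terms containing $\chi$ change $DS$ by at most $2\delta_0\lambda^{p-2}$ and $D\Phi$ by at most $2\delta_0\lambda^{(p-2)/2}$. This is harmless for small $\delta_0(p,\Lambda)$. The map $\pi(|\xi|)\xi$ is monotone and equals $\xi$ for $|\xi|\ge3\lambda$. So \eqref{eq:par2} holds if $N$ is large.

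Note that for $|\xi|\ge\lambda+a$ the maps $\tilde S$, $\tilde\Phi$ do not depend on $x$, and they are of the form \eqref{eq:Uhl} if $D\ge2$.

\emph{Step 2: a strong solution.} By \eqref{eq:par2} and \cite[Thm.~4.2.4]{PR}, the problem
$$dv=\big[\Div\tilde S(x,\nabla v)+K(\Pi-v)\big]dt+\tilde\Phi(x,\nabla v)\,dW,\qquad v(0)=v_0,$$
has a unique variational solution in $W^{1,2}(G)$, with zero boundary values in case (D). It is the weak limit of the Galerkin approximations built from the eigenfunctions of the Laplacian. The corresponding projections $P_j$ do not increase $\|\nabla\cdot\|_{L^2}$ on this space.

For vector fields $V,V'\in W^{1,2}(G;\R^d)$ we shall use
\begin{equation}\label{eq:grisvard}
\int_G\Div V\,\Div V'\ge\int_G\sum_{i,l}\partial_lV_i\,\partial_iV'_l .
\end{equation}
On the torus this is an equality. In case (D) it holds if $V$ and $V'$ are normal to $\partial G$ and $V\cdot V'\ge0$ there. Indeed, the difference of the two sides is then $\int_{\partial G}\varkappa\,V\cdot V'$, where $\varkappa\ge0$ is the sum of the principal curvatures. This is the polarised form of \cite[Thm.~3.1.1.1]{Gr}. If $f\in W^{2,2}\cap W^{1,2}_0$, the boundary condition is met by any two fields that are non-negative multiples of $\nabla f^\alpha$ on $\partial G$. This applies to $\nabla f^\alpha$ and $\tilde S^\alpha(x,\nabla f)$.

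Apply It\^o's formula to $\|\nabla\cdot\|_{L^2}^2$ along the Galerkin approximations. Use \eqref{eq:grisvard} for the term $\int\Delta v\cdot\Div\tilde S$, and then \eqref{eq:par2}. The $x$-derivatives of $H_n$ and $g_n$ produce terms of lower order. In case (D) the noise $\chi g_n$ vanishes near $\partial G$, so it lies in $W^{1,2}_0$. We obtain a bound, independent of $j$, which yields
$$v\in L^2\big(\Omega\times(0,T);W^{2,2}(G)\big).$$

Let $\Psi\in C^2(\R^{d\times D})$ have bounded second derivatives. Apply It\^o's formula to $\int_G\Psi(\nabla P_jv)$, integrate by parts in the term containing $P_j\Div\tilde S$, and let $j\to\infty$. In $L^2(\Omega\times(0,T))$ we have $P_jv\to v$ in $W^{2,2}$, $P_j\Div\tilde S\to\Div\tilde S$ in $L^2$, and $P_j\tilde\Phi\to\tilde\Phi$ in $W^{1,2}$. Therefore, for almost every $t$,
\begin{equation}\label{eq:ito}
\begin{aligned}
\E\int_G\Psi(\nabla v(t))={}&\E\int_G\Psi(\nabla v_0)+K\,\E\int_0^t\!\!\int_GD\Psi(\nabla v):\nabla(\Pi-v)\\
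&-\E\int_0^t\!\!\int_G\Big(\Div D\Psi(\nabla v)\cdot\Div\tilde S-\frac12\sum_kD^2\Psi(\nabla v)(\nabla\tilde\Phi_k,\nabla\tilde\Phi_k)\Big).
\end{aligned}
\end{equation}
Here $\tilde S$ and $\tilde\Phi$ are evaluated at $(x,\nabla v)$ before they are differentiated.

\emph{Step 3: the gradient bound.} We choose $\Psi\ge0$ vanishing for $|\xi|\le\lambda+a$. Then the first term on the right of \eqref{eq:ito} is zero. Moreover, after an application of \eqref{eq:grisvard} the last integrand is supported in $\{|\nabla v|>\lambda+a\}$. On this set $H_n$, $g_n$ and their derivatives do not appear.

Suppose first that $D=1$ and (P) holds. For a unit vector $e\in\R^d$ take $\Psi(\xi)=\Theta(\xi\cdot e)$. Here $\Theta\ge0$ is convex and $C^2$, has bounded second derivative, and vanishes exactly on $(-\infty,\lambda+a]$. The term containing $K$ is non-positive, since $|\nabla\Pi|\le\lambda$. With $\zeta=\nabla\partial_ev$, the last integrand becomes
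$$\Theta''(\partial_ev)\Big(D_\xi\tilde S(\zeta,\zeta)-\tfrac12|D_\xi\tilde\Phi\,\zeta|^2\Big)\ge0 .$$
Thus $\partial_ev\le\lambda+a$ almost everywhere. A countable dense set of directions gives $|\nabla v|\le\lambda+a$.

In all other cases we have the structure \eqref{eq:Uhl}. Take $\Psi(\xi)=\Theta(|\xi|^2/2)$. Now $\Theta\ge0$ is convex and $C^2$, vanishes exactly on $(-\infty,(\lambda+a)^2/2]$, and is affine near infinity. The term containing $K$ is again non-positive, and \eqref{eq:grisvard} applies in both settings.

Write $\xi=\nabla v$ and $y=|\xi|^2/2$. At a given point choose $\varrho\ge0$ and a unit vector $e\in\R^D$ with $\xi^\alpha\cdot\nabla y=\varrho e^\alpha$. Put $\zeta=\nabla y\otimes e$, so that $\xi:\zeta=\varrho$. Each of the maps $J=\tilde S_l$ and $J=\tilde\Phi_k$ has the form $J^\alpha(\xi)=m(|\xi|)\cdot\xi^\alpha$ on the set under consideration. Since $\partial_i\xi^\alpha_j=\partial_j\xi^\alpha_i$,
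$$\sum_{i,\alpha}\xi_i^\alpha\,\partial_i\big(J^\alpha(\nabla v)\big)=m\cdot\nabla y+\frac{\varrho}{|\xi|}\sum_\alpha(m'\cdot\xi^\alpha)e^\alpha=e\cdot DJ(\xi)\zeta .$$
Consequently the last integrand in \eqref{eq:ito} becomes
\begin{align*}
&\Theta'(y)\sum_i\Big(D_\xi\tilde S(\partial_i\xi,\partial_i\xi)-\tfrac12|D_\xi\tilde\Phi\,\partial_i\xi|^2\Big)\\
&\qquad+\Theta''(y)\Big(D_\xi\tilde S(\zeta,\zeta)-\tfrac12\sum_k(e\cdot D_\xi\tilde\Phi_k\zeta)^2\Big).
\end{align*}
Both terms are non-negative by \eqref{eq:par2}. So $|\nabla v|\le\lambda+a$ almost everywhere.

As $v$ is continuous in $L^2$ and $\Lip_{\lambda+a}$ is closed, the bound holds for all $t$. In particular $\psi=1$ and $\pi=0$ along $\nabla v$. Hence \eqref{eq:v} holds with
$$E_n=(S_n-S)(\nabla v)+\chi(\nabla v)(H_n-H_0),\qquad e_n=(\Phi_n-\Phi)(\nabla v)+\chi(\nabla v)(g_n-g_0).\qedhere$$
\end{proof}

We now compare a weak solution $u$ with $v$. The difference $z=u-v$ solves
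\begin{equation}\label{eq:z}
dz=\big[\Div\cA-K(\Pi-v)\big]dt+\cB\,dW ,
\end{equation}
where
\begin{align*}
\cA&=S(\nabla u)-S(\nabla v)+X,&X&=H-\chi(\nabla v)H_0-E_n,\\
\cB&=\Phi(\nabla u)-\Phi(\nabla v)+Z,&Z&=g-\chi(\nabla v)g_0-e_n .
\end{align*}
We measure the dissipation and the error by
\begin{align*}
\cD&=(\mu+|\nabla u|+|\nabla v|)^{p-2}|\nabla z|^2,\\
\cN&=\cN(X,Z)=|X|^{p'}+|Z|^2+\one_{\{p<2\}}\lambda^{2-p}|X|^2 .
\end{align*}
Note that $o_n:=\cN(E_n,e_n)$ tends to zero in $L^1(\Omega\times\Q)$ when $\lambda$ is fixed.

\begin{lemma}\label{lem:point}
Almost everywhere,
\begin{equation}\label{eq:point}
2\cA:\nabla z-|\cB|^2\ge c^{-1}\cD-c\,\cN,\qquad|\cB|^2\le c(\cD+\cN).
\end{equation}
Suppose in addition that $Y\le\eps|\nabla u|^p+h$ with $h\ge0$. Let $m=\max\{2,p'\}$, $0<\delta\le\delta_0$ and $2\eps\le\delta^m$. Choose
\begin{equation}\label{eq:choice}
a=\lambda,\qquad(H_0,g_0)=(H,g)\,\one_{\{Y\le\delta^m\lambda^p\}} .
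\end{equation}
Then \eqref{eq:small} holds, $|\nabla u|^p\one_{\{|\nabla u|>4\lambda\}}\le c\cD$, and
\begin{equation}\label{eq:N}
\cN\le c\delta\,\cD+c\big(\delta+c(\delta)\eps\big)|\nabla u|^p\one_{\{|\nabla u|>\lambda/2\}}+c(\delta)\,h\one_{\{2h>\delta^m\lambda^p\}}+c\,o_n .
\end{equation}
\end{lemma}

\begin{proof}
If $p\ge2$, then $\cD\ge|\nabla z|^p$. If $p<2$, then $\mu\le\lambda$ and $|\nabla v|\le2\lambda$ give $c\cD\ge\min\{\lambda^{p-2}|\nabla z|^2,|\nabla z|^p\}$. In both cases Young's inequality yields $|X||\nabla z|\le\gamma\cD+c(\gamma)\cN$ for every $\gamma>0$. By \eqref{eq:mono} the same bound holds for $|Z||\Phi(\nabla u)-\Phi(\nabla v)|$. Now \eqref{eq:point} follows from \eqref{eq:mono}.

The choice \eqref{eq:choice} gives $|H_0|\le\delta\lambda^{p-1}$ and $|g_0|\le\delta\lambda^{p/2}$, which is \eqref{eq:small}. If $|\nabla u|>4\lambda$, then $|\nabla z|\ge|\nabla u|/2$, and so $|\nabla u|^p\le c\cD$.

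On $\{Y\le\delta^m\lambda^p\}$ we have $(X+E_n,Z+e_n)=(1-\chi(\nabla v))(H,g)$. Hence
$$\cN\le c\delta\lambda^p\one_{\{|\nabla v|>\lambda\}}+c\,o_n .$$
If $|\nabla v|>\lambda$, then either $|\nabla u|>\lambda/2$, or $|\nabla z|\ge\lambda/2$ and $\lambda^p\le c\cD$. This gives \eqref{eq:N} on that set.

On $\{Y>\delta^m\lambda^p\}$ we have $(X+E_n,Z+e_n)=(H,g)$, and therefore $\cN\le c(\delta)Y+c\,o_n$. If $\eps|\nabla u|^p\ge h$, then $Y\le2\eps|\nabla u|^p$, which forces $|\nabla u|>\lambda$. Otherwise $Y\le2h$, and $2h>\delta^m\lambda^p$.
\end{proof}

\section{Global estimates}\label{sec:global}

\begin{theorem}[Maximal regularity]\label{thm:global}
Assume (P) or (D). Let $1<p<q<\infty$ and $r=q-p+2$. There are $\eps>0$ and $C$, depending only on $p$, $q$ and $\Lambda$, with the following property. If $u$ is a weak solution to \eqref{eq:main} and
\begin{equation}\label{eq:data}
|H|^{p'}+|g|^2\le\eps|\nabla u|^p+h\qquad\text{with }h\ge\mu^p ,
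\end{equation}
then
$$\E\bigg[\sup_{t\in[0,T]}[u(t)]_{r,2\mu}^r+\int_\Q|\nabla u|^q\,dx\,dt\bigg]\le C\,\E\bigg[[u_0]_r^r+\int_\Q h^{q/p}\,dx\,dt\bigg].$$
\end{theorem}

The choice $h=\mu^p+|H|^{p'}+|g|^2$ gives \eqref{eq:CZ}.

\begin{proof}
We may assume that the right-hand side is finite. Put
\begin{gather*}
\cU(\lambda)=\E\int_\Q|\nabla u|^p\one_{\{|\nabla u|>\lambda\}},\qquad\mathcal H(\lambda)=\E\int_\Q h\one_{\{2h>\delta^m\lambda^p\}},\\
\mathcal I(\lambda)=\E\dist_{L^2}(u_0,\Lip_\lambda)^2 .
\end{gather*}
Let $\lambda>0$ with $\lambda\ge\mu$. Apply Proposition \ref{prop} with \eqref{eq:choice}, $K=0$, and with $v_0$ the $L^2$-projection of $u_0$ onto $\Lip_\lambda$. It\^o's formula for \eqref{eq:z} reads
$$\|z(t)\|_{L^2}^2+\int_0^t\!\!\int_G\big(2\cA:\nabla z-|\cB|^2\big)=\|u_0-v_0\|_{L^2}^2+2\sum_k\int_0^t\!\!\int_Gz\cdot\cB_k\,dx\,d\beta_k .$$
Taking expectations and using \eqref{eq:point}, we bound $\E\int_\Q\cD$ by $c\mathcal I(\lambda)+c\,\E\int_\Q\cN$. By the Burkholder--Davis--Gundy inequality, the expected supremum of the martingale is at most $\frac12\E\sup_t\|z\|_{L^2}^2+c\,\E\int_\Q|\cB|^2$. Therefore
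\begin{equation}\label{eq:energy}
\E\sup_t\|z(t)\|_{L^2}^2+\E\int_\Q\cD\le c\,\mathcal I(\lambda)+c\,\E\int_\Q\cN .
\end{equation}
We insert \eqref{eq:N} and absorb the term $c\delta\cD$ for small $\delta$. Then we use $v(t)\in\Lip_{2\lambda}$ and let $n\to\infty$. The result is
\begin{equation}\label{eq:level}
\E\sup_t\dist_{L^2}(u(t),\Lip_{2\lambda})^2+\cU(4\lambda)\le c\big(\delta+c(\delta)\eps\big)\cU(\lambda/2)+c(\delta)\mathcal H(\lambda)+c\,\mathcal I(\lambda).
\end{equation}

The bound for $\cU(4\lambda)$ remains true for $0<\lambda<\mu$. Indeed, in that case $\cU(4\lambda)\le\cU(4\mu)+(4\mu)^p|\Q|$. Moreover $\mu^p|\Q|\le\mathcal H(\lambda)$, and the right-hand side of \eqref{eq:level} is non-increasing in $\lambda$.

Set $I(L)=\int_0^L\lambda^{q-p-1}\cU(\lambda)\,d\lambda$, which is finite for every $L<\infty$. Multiply the bound for $\cU(4\lambda)$ by $\lambda^{q-p-1}=\lambda^{r-3}$ and integrate over $(0,L)$. By Fubini's theorem,
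$$I(4L)\le c\,8^{q-p}\big(\delta+c(\delta)\eps\big)I(L/2)+c(q,\delta)\,\E\Big[[u_0]_r^r+\int_\Q h^{q/p}\Big].$$
Choose $\delta$, and then $\eps$, so that the factor in front of $I(L/2)$ is at most $\frac12$. We absorb this term and let $L\to\infty$. Since $(q-p)I(\infty)=\E\int_\Q|\nabla u|^q$, the gradient estimate follows. Integrating \eqref{eq:level} against $\lambda^{r-3}$ over $(\mu,\infty)$ now gives the bound for the supremum.
\end{proof}

\begin{remark}
The functional $[\cdot]_r$ measures $1-\frac2r$ derivatives in $L^r$, as the trace space of the linear theory does when $p=2$. To see one direction, extend $f$ by zero in case (D). For every shift $y$ we have
$$\big\|\big(|f(\cdot+y)-f|-\lambda|y|\big)_+\big\|_{L^2}\le2\dist_{L^2}(f,\Lip_\lambda).$$
Squaring and integrating against $\lambda^{r-3}$ gives
$$\|f(\cdot+y)-f\|_{L^r}^r\le c(r)\big(|y|^{r-2}[f]_{r,2\mu}^r+|y|^r\mu^r|G|\big).$$
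By the Sobolev embedding for Nikolskii spaces, Theorem \ref{thm:global} thus makes $u(t)$ H\"older continuous with exponent $1-\frac{d+2}r$, uniformly in $t$, as soon as $q>p+d$.
\end{remark}

Bounded data do not give a bounded gradient, even for the heat equation. A thinner transition layer for $\chi$ yields the following substitute. For $p=2$ it is the John--Nirenberg rate.

\begin{theorem}[Exponential integrability]\label{thm:exp}
Assume (P) or (D), $\mu\le1$, $u_0\in\Lip_1$ and $|H|^{p'}+|g|^2\le1$. Let $\gamma=\min\{p/2,\,p-1\}$. Then every weak solution satisfies
$$\E\int_\Q\exp\big(c^{-1}|\nabla u|^\gamma\big)\,dx\,dt\le c\,|\Q| .$$
\end{theorem}

\begin{proof}
Let $\delta\le\delta_0$ and $a=\delta^{-1}\lambda^{1-\gamma}$, with $\lambda\ge1$ so large that $a\le\lambda/2$. Then $(H_0,g_0)=(H,g)$ satisfies \eqref{eq:small}. We take $v_0=u_0$ and $K=0$. Since $\lambda^{p-2}a^2=\delta^{-2}\lambda^{(2-p)_+}$,
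$$\cN\le c\delta^2\lambda^{p-2}a^2\one_{\{|\nabla v|>\lambda\}}+c\,o_n .$$
On each of the sets $\{|\nabla u|>\lambda+2a\}$ and $\{|\nabla v|>\lambda,\ |\nabla u|\le\lambda-a\}$ we have $|\nabla z|\ge a$ and $c\cD\ge\lambda^{p-2}a^2$.

Let $\mathcal M(s)$ be the measure of $\{|\nabla u|>s\}$ in $\Omega\times\Q$. For small $\delta=\delta(p,\Lambda)$, the energy inequality \eqref{eq:energy} gives, after absorption and $n\to\infty$,
$$\mathcal M(\lambda+2a)\le c\delta^2\mathcal M(\lambda-a)\le\tfrac12\mathcal M(\lambda-a).$$
Furthermore $(\lambda+2a)^\gamma-(\lambda-a)^\gamma\le c/\delta$. Iteration shows $\mathcal M(s)\le c|\Q|\exp(-s^\gamma/c)$, which implies the claim.
\end{proof}

\section{Interior estimates}\label{sec:local}

Now let $G\subset\R^d$ be any bounded open set, with no boundary condition. We take $\mu=1$. Degenerate problems are covered by Corollary \ref{cor}.

\begin{theorem}[Interior higher integrability]\label{thm:local}
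Let $1<p<q<\infty$ and $\bar q>q\max\{1,2/p\}$. There is $\eps=\eps(p,q,\Lambda)>0$, non-increasing in $q$, with the following property. Let $u$ be a weak solution to \eqref{eq:main} satisfying \eqref{eq:data}. Then for all $G'\Subset G$, $t_0\in(0,T)$ and stopping times $\tau\le T$,
$$\E\int_{t_0\wedge\tau}^\tau\int_{G'}|\nabla u|^q\le C\cX,\qquad\cX:=1+\E\int_0^\tau\!\!\int_G\big(|\nabla u|^p+|u|^{\bar q}+h^{q/p}\big).$$
The constant $C$ does not depend on $u$, the data or $\tau$.
\end{theorem}

We need the Lipschitz truncation of Acerbi and Fusco \cite{AF} in the following form. There is $c_1=c_1(d,D)\in(0,1)$ such that for every $f\in W^{1,p}$ on a torus and every $\lambda>0$ there is $f_\lambda\in\Lip_\lambda$ with
\begin{equation}\label{eq:AF}
|\{f\ne f_\lambda\}|\le C\lambda^{-p}\int_{\{|\nabla f|>c_1\lambda\}}|\nabla f|^p .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:local}]
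Assume $\cX<\infty$. It suffices to treat a ball $G'=B_R$ with $B_{2R}\Subset G$. We regard $B_{2R}$ as a subset of a torus and apply Section \ref{sec:max} there, with the data extended by zero. The symbol $\iint$ stands for integration over $(0,\tau)\times B_{2R}$.

Constants $C$ may depend on all fixed parameters, but not on $\lambda$ or $n$. The level $\lambda$ is always larger than a constant $\lambda_0$ of this kind. Constants $c$ still depend only on $p$ and $\Lambda$.

\emph{Step 1: parameters and cut-off functions.} Choose $\theta>0$ so small that $\sigma:=\min\{1,p/2\}-2\theta\ge q/\bar q$. Put
$$\ell=\lambda^\sigma,\qquad K=\lambda^{(p-2)_++3\theta},\qquad\text{so that}\quad K\ell^2=\lambda^{p-\theta}.$$
We let the cylinder shrink as the level grows. For $\lambda\ge1$ define
\begin{gather*}
Q_\lambda=\big(t_0(1-\lambda^{-\theta/3}),T\big)\times B^\lambda,\qquad B^\lambda=B_{R(1+\lambda^{-\theta/3})},\\
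\cU(\lambda)=\E\iint\one_{Q_\lambda}|\nabla u|^p\one_{\{|\nabla u|>\lambda\}} .
\end{gather*}
Take a smooth $\eta$ with values in $[0,1]$, equal to $1$ on $Q_{4\lambda}$ and to $0$ outside $Q_{2\lambda}$, with $|\nabla\eta|+|\partial_t\eta|\le C\lambda^{\theta/3}$. Let $w=\eta^k$. We distinguish the cases $\eta\ge\lambda^{-\theta/3}$ and $\eta<\lambda^{-\theta/3}$. For a sufficiently large $k=k(q,\theta)$ this gives
\begin{equation}\label{eq:w}
|\nabla w|+|\partial_tw|\le\lambda^\theta w+\lambda^{-q-3}.
\end{equation}

\emph{Step 2: the target of the feedback.} Let $T_\ell$ be the nearest point projection of $\R^D$ onto the ball of radius $\ell$. Take $\tilde\eta\in C_0^\infty(B^\lambda;[0,1])$ equal to $1$ on $B^{2\lambda}$, with $|\nabla\tilde\eta|\le C\lambda^{\theta/3}$. The function $f=\tilde\eta\,T_\ell u(t)$ satisfies
$$|f|\le\ell,\qquad|\nabla f|\le|\nabla u|\one_{B^\lambda}+c_1\lambda/2 .$$
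Let $\Pi(t)$ be its $L^2$-projection onto the closed convex set $\{\varphi\in\Lip_\lambda:|\varphi|\le\ell\}$. This defines a continuous adapted process.

The function $T_\ell f_\lambda$ is a competitor for the projection, so $\|f-\Pi\|_{L^2}^2\le4\ell^2|\{f\ne f_\lambda\}|$. On the support of $w$ we have $|u-f|\le|u|\one_{\{|u|>\ell\}}$. Hence \eqref{eq:AF} yields
\begin{equation}\label{eq:target}
K\,\E\iint w|u-\Pi|^2\le C\lambda^{-\theta}\cU(c_1\lambda/2)+2\lambda^p\,\E\iint\Big(\frac{|u|}\ell\Big)^2\one_{\{|u|>\ell\}} .
\end{equation}

\emph{Step 3: moments of $v$.} Let $v$ be given by Proposition \ref{prop} with \eqref{eq:choice}, with $v_0=0$, and with the above $K$ and $\Pi$. Its gradient is bounded by $2\lambda$. The flux and the noise coefficient in \eqref{eq:v} are bounded by $c\lambda^{p-1}$ and $c\lambda^{p/2}$.

For even $j$, It\^o's formula shows that the drift of $\int|v|^j$, taken over the torus, is at most
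$$\int\Big(c(j)\lambda^p|v|^{j-2}+jK\ell|v|^{j-1}-jK|v|^j\Big)\le K\Big(C\big(\lambda^p/K+\ell^2\big)^{j/2}-\int|v|^j\Big).$$
Since $\lambda^p/K=\lambda^{2\sigma+\theta}$ and $\sigma\le1-2\theta$, we conclude that
\begin{equation}\label{eq:mom}
\sup_t\E\int|v(t)|^j\le C(j)\,\lambda^{j(1-3\theta/2)} .
\end{equation}

\emph{Step 4: the weighted energy inequality.} Apply It\^o's formula to $\int w|z|^2$, which vanishes at $t=0$. We use \eqref{eq:point} and
$$2z\cdot(\Pi-v)=2|z|^2-2z\cdot(u-\Pi)\ge|z|^2-|u-\Pi|^2 .$$
This gives
\begin{equation}\label{eq:wen}
\begin{aligned}
\E\iint w\big(c^{-1}\cD+K|z|^2\big)\le{}&\E\iint w\big(c\,\cN+K|u-\Pi|^2\big)\\
&+\E\iint\big(|\partial_tw||z|^2+2|\nabla w||\cA||z|\big).
\end{aligned}
\end{equation}
We estimate the last integral by \eqref{eq:w}. By Young's inequality and \eqref{eq:mom}, the part containing $\lambda^{-q-3}$ is at most
$$C\lambda^{-q-3}\,\E\iint\big(|z|^2+|z|^p+|\cA|^{p'}\big)\le C\lambda^{p-q-1}\cX .$$

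For the other part put $s=\lambda^\theta|z|$ and $\kappa=(1+|\nabla u|+|\nabla v|)^{p-2}$. By \eqref{eq:mono}, for every $\gamma>0$,
$$|\cA|s\le\gamma\cD+c(\gamma)\kappa s^2+|X|s .$$
If $p\le2$, then $\kappa\le1$ and $|X|s\le\cN+s^2$. If $p>2$, we use
$$\kappa\le c(\lambda^{p-2}+|\nabla z|^{p-2}),\qquad|\nabla z|^p\le\cD,\qquad|X|s\le\cN+s^p ,$$
together with $s^p\le\lambda^{p-2}s^2+s^p\one_{\{s>\lambda\}}$. In both cases
$$\lambda^\theta\big(|z|^2+2|\cA||z|\big)\le\gamma\cD+c\,\cN+c(\gamma)\lambda^{(p-2)_++2\theta}|z|^2+c(\gamma)\one_{\{p>2\}}s^p\one_{\{s>\lambda\}} .$$
For small $\gamma$ and large $\lambda$, the first and third terms are absorbed by the left-hand side of \eqref{eq:wen}. For the last one we use $|z|\le2\max\{|u|,|v|\}$ and $\lambda^{1-\theta}\ge2\ell$. For $j\ge p$ they imply
$$s^p\one_{\{s>\lambda\}}\le c\lambda^p\Big(\frac{|u|}\ell\Big)^p\one_{\{|u|>\ell\}}+c(j)\lambda^p\Big(\frac{|v|}{\lambda^{1-\theta}}\Big)^j .$$
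If $j\theta/2\ge q+1$, then by \eqref{eq:mom} the term containing $v$ contributes at most $C\lambda^{p-q-1}$.

\emph{Step 5: conclusion.} Insert these bounds, \eqref{eq:N} and \eqref{eq:target} into \eqref{eq:wen}. Take $\delta$ small and let $n\to\infty$. With $\bar p=\max\{2,p\}$ we obtain, for $\lambda\ge\lambda_0$,
\begin{align*}
\cU(4\lambda)\le{}&c\big(\delta+c(\delta)\eps\big)\cU(\lambda/2)+C\lambda^{-\theta}\cU(c_1\lambda/2)+C\lambda^{p-q-1}\cX\\
&+C\,\E\iint\Big(h\one_{\{2h>\delta^m\lambda^p\}}+\lambda^p\Big(\frac{|u|}\ell\Big)^{\bar p}\one_{\{|u|>\ell\}}\Big).
\end{align*}
Multiply by $\lambda^{q-p-1}$ and integrate over $(\lambda_0,L)$. Choose $\delta$ and $\eps$ such that $c\,8^{q-p}(\delta+c(\delta)\eps)\le\frac14$, and then $\lambda_0$ large. The first two terms are absorbed as in the proof of Theorem \ref{thm:global}. Bounded ranges of $\lambda$ contribute at most $C\cX$, because $\cU\le\cX$. Since $\sigma\bar p<p<q$,
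$$\int_1^\infty\lambda^{q-1}\Big(\frac{|u|}{\lambda^\sigma}\Big)^{\bar p}\one_{\{|u|>\lambda^\sigma\}}\,d\lambda\le C|u|^{q/\sigma}\one_{\{|u|>1\}}\le C|u|^{\bar q}.$$
Letting $L\to\infty$, we find $\int_1^\infty\lambda^{q-p-1}\cU(\lambda)\,d\lambda\le C\cX$. Every $Q_\lambda$ contains $(t_0,T)\times B_R$, so Fubini's theorem completes the proof.
\end{proof}

We now allow $S$ and $\Phi$ to depend on $x$. For each fixed $x$ they are to satisfy the assumptions of Section 2 with $\mu=1$ and the same $\Lambda$. We also require
\begin{equation}\label{eq:cont}
|S(x,\xi)-S(x',\xi)|^{p'}+|\Phi(x,\xi)-\Phi(x',\xi)|^2\le\varpi(|x-x'|)(1+|\xi|)^p ,
\end{equation}
where $\varpi$ is deterministic and $\varpi(0+)=0$. The subscript $loc$ refers to compact subsets of $(0,T]\times G$.

\begin{corollary}[Continuous coefficients]\label{cor}
Assume \eqref{eq:cont} and $q>p$. Let $u$ be a weak solution. Suppose that for every $\eps>0$ there is a constant $C_\eps$ with
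$$|H|^{p'}+|g|^2\le\eps|\nabla u|^p+C_\eps\big(h+|u|^2+|u|^p\big),$$
where $h\ge0$ is progressively measurable and $h\in L^{q/p}_{loc}$ almost surely. Suppose also that one of the following holds:
\begin{enumerate}
\item $p>\frac{2d}{d+2}$;
\item $u\in L^{\bar q}_{loc}$ almost surely, for some $\bar q>q\max\{1,2/p\}$.
\end{enumerate}
Then $\nabla u\in L^q_{loc}$ almost surely.
\end{corollary}

\begin{proof}
Freeze the coefficients at the centre of a small ball and move the differences into $H$ and $g$. By \eqref{eq:cont}, condition \eqref{eq:data} then holds in that ball, with $h$ replaced by $C(1+h+|u|^2+|u|^p)$.

In case (b), apply Theorem \ref{thm:local} on this ball, starting from a positive time. Let $\tau$ be the first time at which the integral of $|u|^{\bar q}+h^{q/p}$ reaches $j$, or $\tau=T$ if there is none. Then $\cX<\infty$, and almost surely $\tau=T$ for large $j$. The claim follows.

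In case (a), fix $1<\gamma<\frac{d+2}d\min\{1,p/2\}$. Suppose that $\nabla u\in L^{q_0}_{loc}$ almost surely for some $q_0\in[p,q)$. Since $u\in C([0,T];L^2)$, the parabolic Sobolev inequality gives $u\in L^{q_0(d+2)/d}_{loc}$. So (b) applies with $\min\{q,\gamma q_0\}$ in place of $q$. Starting from $q_0=p$, we reach $q$ in finitely many steps.
\end{proof}

\begin{remark}
\begin{enumerate}
\item The difference $|\xi|^{p-2}\xi-(1+|\xi|^2)^{(p-2)/2}\xi$ is $o(|\xi|^{p-1})$ at infinity and can be put into $H$. Thus Corollary \ref{cor} includes the degenerate and the singular $p$-Laplace system.
\item Any noise coefficient bounded by $C(1+|u|+|\nabla u|^s)$ with $s<p/2$ can be put into $g$, without any continuity assumption. For $p>2$ this includes transport noise $g_k=(b_k\cdot\nabla)u$ with $\sum_k|b_k|^2\in L^\infty$. It also includes the Stratonovich correction $H=\frac12\sum_k(b_k\otimes b_k)\nabla u$ for divergence-free $b_k$. In these cases, if $p>\frac{2d}{d+2}$, every weak solution has $\nabla u\in L^q_{loc}$ for all $q<\infty$, almost surely.
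\item In setting (D) we assumed $\Phi=0$. Gradient noise of critical size creates singularities at the boundary already for linear equations \cite{Kr2}. We do not know for which nonlinear $\Phi$ the Dirichlet problem admits \eqref{eq:CZ} for all $q$.
\end{enumerate}
\end{remark}

\end{document}
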